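\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[subsubsection]{Example}
\numberwithin{equation}{section}
\renewcommand\labelenumi{\textup{(\roman{enumi})}}
\newcommand\ch{\check}
\newcommand\mf{\mathfrak}
\newcommand\msf{\mathsf}
\newcommand\bs{\backslash}
\newcommand\ol{\overline}
\newcommand\FF{\mathbb F}
\newcommand\CC{\mathbb C}
\newcommand\cD{\mathcal D}
\newcommand\cZ{\mathcal Z}
\newcommand\cY{\mathcal Y}
\newcommand\bc{\mathbf c}
\newcommand\mB{\mathfrak B}
\newcommand\Dsat{\mathcal D_{\mathrm{sat}}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\IC{\mathrm{IC}}
\newcommand\Fr{\mathrm{Fr}}
\newcommand\br[1]{\langle#1\rangle}
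\DeclareMathOperator\tr{tr}
\DeclareMathOperator\val{val}
\DeclareMathOperator\len{len}
\DeclareMathOperator\Exp{Exp}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\chr{ch}
\DeclareMathOperator\codim{codim}

\title{IC functions of affine spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an affine spherical $G$-variety. When its dual group is $\ch G$, Sakellaridis and Wang described the IC function of its arc space by a Kashiwara crystal, and conjectured that this crystal comes from a symplectic representation of the $L$-group. We prove their conjecture. We then remove the hypothesis on the dual group. For split $X$ in large characteristic, with connected generic Borel stabilizers and an eigen-volume form, we give a closed formula for the IC function, whatever the singularities of $X$. It is the generating series of an explicit unramified $L$-factor.
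\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The conjectures of Sakellaridis and Wang}

Let $\FF$ be a field with $q$ elements, $\mf o=\FF[\![t]\!]$ and $F=\FF(\!(t)\!)$. Let $X$ be an affine spherical variety for a connected reductive group $G$, with open $G$-orbit $X^\bullet$ and open Borel orbit $X^\circ=x_0B$. The trace of Frobenius on the intersection complexes of finite-dimensional models of the arc space defines the \emph{IC function} $\Phi_0$ on $X(\mf o)\cap X^\bullet(F)$ \cite{BNS}. It has been expected since \cite{SaRS} that $\Phi_0$ generates an unramified $L$-factor. This is known for the horospherical varieties attached to parabolic subgroups \cite{BFGM}, and for toric varieties and $L$-monoids \cite{BNS}.

The most general result for singular $X$ that we know of is due to Sakellaridis and Wang \cite{SW}. They assume that $B$ acts freely on $X^\circ$ and that every simple root is a spherical root of type $T$, so that $\ch G_X=\ch G$. They write the Radon transform of $\Phi_0$ as a product indexed by one half of a seminormal crystal $\mB_X$. They conjecture that $\mB_X$ is the crystal of a representation, and prove it when the valuations of the colors are minuscule.

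To state our first result, let $\ch\Lambda_X$ be the weight lattice of $\ch G_X$, and $\mf c_X\subset\ch\Lambda_X$ the strictly convex monoid dual to the weights of $B$-eigenfunctions on $X$. It contains the monoid $\mf c_X^{\cD}$ generated by the valuations $\nu_D$ of the colors, and the monoid $\mf c_X^-$ of its antidominant elements. Let $\Dsat$ be the finite set of indecomposable elements $\theta\ne0$ of $\mf c_X^-$ that do not belong to $\mf c_X^-+(\mf c_X^{\cD}\smallsetminus0)$. Write $V^\theta$ for the irreducible $\ch G_X$-module of lowest weight $\theta$. In \S\ref{ss:S} we attach to the colors a symplectic $\ch G_X$-module $S_X$ with a polarization $S_X^+\oplus S_X^-$.

\begin{thm}[See Section \ref{s:crystal}]\label{thm:SW}
Let $X$ satisfy the hypotheses \textup{(1.1)} and \S2.2 of \cite{SW}.
\begin{enumerate}
\item The crystal $\mB_X$ is the crystal basis of the $\ch G$-module
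\[V_X=S_X\oplus\bigoplus_{\theta\in\Dsat}\bigl(V^\theta\oplus(V^\theta)^*\bigr).\]
\item Suppose that $G$, $X$ and an eigen-volume form on $X^\bullet$ are defined over $\FF$; we do not assume that they are split. Then $V_X$ extends to a representation of ${}^LG$ with a symplectic form valued in $\ol{\mathbb Q}_\ell(1)$ and an ${}^LT$-stable polarization $V_X^+\oplus V_X^-$, the weights of $V_X^+$ lying in $\mf c_X$, such that in the notation of \cite{SW}
\[(\eta\delta)^{\frac12}\pi_!\Phi_0=\tr_{\ch T}(\Fr,\Sym^\bullet(\ch{\mf n}(1)))^{-1}\cdot\tr_{\ch T}(\Fr,\Sym^\bullet V_X^+).\]
\end{enumerate}
\end{thm}

These are Conjectures 1.3.3 and 1.1.1 of \cite{SW}.

\subsection{Arbitrary dual groups}\label{ss:general}

Now start with an affine spherical $G$-variety $X$ over $\CC$ such that
\begin{equation}\label{hyp}
\parbox{.84\linewidth}{the stabilizer of $x_0$ in $B$ is connected, and $X^\bullet$ carries a $G$-eigen-volume form $\omega$.}
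\end{equation}
Let $P=LU$ be the stabilizer of $X^\circ$, so that $X^\circ\cong T_X\times U$ for a quotient torus $T_X$ of $L$. Let $\mf h$ be the eigencharacter of $\omega$ and $2\rho_P$ the sum of the roots of $U$. Then $\kappa=\mf h+2\rho_P$ is a character of $T_X$. After reduction to $\FF$, put $v=q^{-1/2}$ and define the normalized Radon transform by
\[\cZ(\Phi)=\sum_{\lambda\in\ch\Lambda_X}v^{\br{\kappa,\lambda}}e^\lambda\int_{U(F)}\Phi(x_0t^\lambda u)\,du .\]

Write $\lambda\mapsto\bar\lambda$ for the projection from the coweight lattice $\ch\Lambda$ of $G$ to $\ch\Lambda_X$. For a root $\alpha$ of $U$ put $x_\alpha=v^{\br{2\rho_L,\ch\alpha}}e^{\bar{\ch\alpha}}$. Let $\ch\Phi_X^+$ be the set of positive roots of $\ch G_X$, and $[n]=v^{-n}+v^{2-n}+\dots+v^n$. We define a rational function $\bc_P$ and a multiset $\mf M$ of pairs $(\mu,n)\in\ch\Lambda_X\times\mathbb N$ by
\begin{equation}\label{defM}
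\bc_P=\prod_{\alpha\in U}\frac{1-v^2x_\alpha}{1-x_\alpha},\qquad
\sum_{\alpha\in U}x_\alpha=\sum_{\ch\gamma\in\ch\Phi_X^+}e^{\ch\gamma}+\sum_{(\mu,n)\in\mf M}[n]e^\mu .
\end{equation}
Thus $\mf M$ records the decomposition of the dual nilradical $\ch{\mf u}$, less the roots of $\ch G_X$, under $\ch T_X$ and the principal $\mathrm{SL}_2$ of $\ch L$. Finally, counting weights with multiplicity, set
\begin{equation}\label{defE}
E^\bullet=\frac{\prod_{\ch\gamma\in\ch\Phi_X^+}(1-e^{\ch\gamma})}{\prod_{(\mu,n)\in\mf M}(1-v^{n+2}e^\mu)\prod_{\mu\in S_X^+}(1-ve^\mu)},\qquad
E_X=\frac{E^\bullet}{\prod_{\theta\in\Dsat}\prod_{\mu\in V^\theta}(1-v^{\br{\kappa,\theta}}e^\mu)} .
\end{equation}
Such fractions are always expanded as series supported in $\mf c_X$.

\begin{thm}[See \S\ref{ss:proof}]\label{thm:main}
Assume \eqref{hyp}. There is a split model of $(G,X)$ over a finitely generated subring $R\subset\CC$ such that, over every finite field $\FF$ which is an $R$-algebra,
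\[\cZ(\Phi_0)=\bc_P\,E_X .\]
Moreover, for antidominant $\theta$, the number $v^{\br{\kappa,\theta}}\Phi_0(x_0t^\theta)$ is the coefficient of $e^\theta$ in $E_X$.
\end{thm}

The points $x_0t^\theta$ represent all $G(\mf o)$-orbits, so this determines $\Phi_0$.

\begin{cor}[See \S\ref{ss:planch}]\label{cor:planch}
If in addition $\br{\kappa,\theta}>0$ for all $\theta\in\Dsat$, then $\Phi_0$ is square integrable for $|\omega|$. Its Plancherel density on the compact form of $\ch T_X$ is $|E_X(\chi)|^2d\chi$, up to a constant depending only on $X^\bullet$ and the measures.
\end{cor}

\begin{eg}
Let $X$ be the variety of $n\times n$ matrices of rank at most $r$, where $0<r<n$, under $\mathrm{GL}_n\times\mathrm{GL}_n$. Here $\ch G_X=\mathrm{GL}_r$, $S_X=0$ and $\Dsat=\emptyset$. In the standard coordinates $z_i$ on $\ch T_X$,
\[E_X=\prod_{i<j}\frac{1-z_i/z_j}{1-q^{-1}z_i/z_j}\ \prod_{i=1}^r\bigl(1-q^{-(n-r+1)/2}z_i\bigr)^{-2}.\]
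\end{eg}

The $L$-factor in $|E_X|^2$ has the shape predicted for smooth $X$ in \cite[\S4, \S9]{BZSV}, and our $S_X$ is modeled on the part of \cite[Definition 4.3.7]{BZSV} that comes from colors. For affine homogeneous varieties the density was computed in \cite{SaSph}, under additional assumptions, in terms of a representation of $\ch T_X$. See \cite[Remark 1.13]{Boi} for the present state of the comparison between those two descriptions.

Theorem \ref{thm:main} leaves out disconnected stabilizers, and with them the spherical roots of type $N$. When $\ch G_X\neq\ch G$ it also leaves out non-split forms and small characteristics.

\subsection{The method}

Theorem \ref{thm:main} is proved by the principle of Kazhdan and Lusztig \cite{KL} that self-duality and a degree bound determine an intersection complex. Poincar\'e duality on a compact Zastava space shows that a certain plethystic logarithm of $\cZ(\Phi_0)$ is symmetric under $v\mapsto v^{-1}$. It is therefore enough to know $\cZ(\Phi_0)/\bc_PE^\bullet$ modulo $v^2$, and this follows from a formula of Macdonald type. We need no semi-smallness, which fails for general $\ch G_X$. The Zastava models go back to Drinfeld \cite{Dr}, and an induction on such spaces is also the basis of \cite{BFGM}.

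The formula of Macdonald type, and its proof by functional equations along Knop's action, are due to Sakellaridis \cite{SaSph}; see \cite{SaSat} for its inversion and \cite{Bri} for the paths of orbits involved. We give a proof because we need it for quasi-affine varieties over $\FF(\!(t)\!)$, with its factors identified as in \eqref{defE}.

Theorem \ref{thm:SW} rests on a different observation. When the valuation of a color is dominant, the corresponding components of $\mB_X$ are hypersurfaces in Mirkovi\'c--Vilonen cycles.

\subsection{Organization and notation}

Section \ref{s:colors} contains the combinatorics, and Section \ref{s:radon} the harmonic analysis. Theorem \ref{thm:main} is proved in Section \ref{s:models}. Section \ref{s:crystal} proves Theorem \ref{thm:SW}, and uses only the definition of $S_X$ from what precedes it.

We fix $\ol{\mathbb Q}_\ell\cong\CC$. We write $B=TN$ and $K=G(\mf o)$, and $J\subset K$ for the preimage of $B(\FF)$. The Weyl groups of $G$ and $\ch G_X$ are $W$ and $W_X$. We put $\delta=|e^{2\rho}|$ and $\eta=|e^{\mf h}|$. For a simple root $\beta$, the parabolic $P_\beta=M_\beta U_\beta$ is that of semisimple rank one. Haar measures give volume one to $\mf o$-points. Statements of \cite{SW} are numbered as in its arXiv version.

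\section{Spherical roots and colors}\label{s:colors}

In Sections \ref{s:colors}--\ref{s:models} we assume \eqref{hyp}. Extending $G$ by a central torus, we may suppose $[G,G]$ simply connected. Statements on the structure of $X$ are proved over $\CC$. They involve finitely many orbits, stabilizers and morphisms. We choose $R$ so that these are defined over $R$, the orbits and stabilizers are smooth, all tori are split, and the statements hold in every fiber.

\subsection{Spherical roots}\label{ss:roots}

We use the standard structure theory \cite{BLV,KnLV,Lun,KS,SV}. Fix a $B$-eigenfunction $f_0$ on $X$ whose weight $\chi_0$ is positive on $\mf c_X\smallsetminus0$. Then $X^\circ=\{f_0\ne0\}$, and $\chi_0$ is positive on the coroots of $U$. The value of $\omega$ on the vector fields of $T_XU$ is an eigenfunction of weight $\kappa$ vanishing on every color. Hence $\kappa$ is positive on $\mf c_X^{\cD}\smallsetminus0$.

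Let $\alpha$ be a simple root not in $L$. If it is not a spherical root, it moves one color, of valuation $\bar{\ch\alpha}$. Otherwise it moves two colors, whose valuations have sum $\bar{\ch\alpha}$ and pair to $1$ with $\alpha$ and with $\kappa$.

Let $\Delta_X$ be the set of normalized spherical roots, that is, of simple coroots of $\ch G_X$. The weight lattice of $X$ is saturated by \eqref{hyp}, so there are no roots of type $N$. The classification in rank one \cite{Akh,BL} leaves the possibilities in the first three columns below. They give the support of $\gamma\in\Delta_X$, its coefficients in Bourbaki's numbering, and the simple roots of the support which are not in $L$.

\begin{center}\footnotesize\setlength\tabcolsep{3.5pt}
\begin{tabular}{r|lll|ll|l|l}
&support&$\gamma$&not in $L$&$\beta_1,\dots,\beta_d$&$\beta$&$k_1,\dots,k_d$&$\mf M_\gamma$\\\hline
1&$A_1$&$1$&$1$&none&$1$&none&$\emptyset$\\
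2&$A_n,B_n$&$1\dots1$&$1,n$&$1,\dots,n-1$&$n$&$2-n,\dots,n-2$&$(\mu,n-2),(\mu',n-2)$\\
3&$G_2$&$11$&$1,2$&$2$&$1$&$0$&$(\mu,0),(\mu',0)$\\
4&$C_n$&$12\dots21$&$1,2$&$2,\dots,n,\dots,2$&$1$&$4-2n,\dots,2n-4$&$(\mu,2n-4),(\mu',2n-4)$\\
5&$C_n$&$12\dots21$&$2$&$2,\dots,n,\dots,2$&$1$&$3-2n,\dots,2n-5$&$(\mu,2n-3),(\mu,2n-5)$\\
6&$F_4$&$1232$&$4$&$4,3,2,1,3,2,3$&$4$&$-9,-7,-5,-3,-3,-1,1$&$(\mu,9),(\mu,3)$\\
7&$B_n$&$1\dots1$&$1$&$1,\dots,n-1$&$n$&$3-2n,\dots,-1$&$(\mu,2n-3)$\\
8&$G_2$&$21$&$1$&$1,2$&$1$&$-3,-1$&$(\mu,3)$\\
9&$D_n$&$2\dots211$&$1$&$1,\dots,n-2$&$n-1,n$&$4-2n,\dots,-2$&$(\ch\gamma,2n-4)$\\
10&$B_3$&$123$&$3$&$3,2$&$1,3$&$-4,-2$&$(\ch\gamma,4)$
\end{tabular}
\end{center}
Here $n\ge2$, and $n\geq3$ for $C_n$. For $D_2=A_1\times A_1$ neither root is in $L$. The dots in the column of the $k_j$ indicate steps of $2$.

The other columns are computations in the root system. Put $w_j=s_{\beta_j}\cdots s_{\beta_1}$. The reflection $s_\gamma\in W_X$, lifted to the element of $W$ that preserves the simple roots of $L$, has the reduced expression $w_d^{-1}s_\beta w_d$. In rows 9 and 10 there are two middle roots $\beta,\beta'$, and the expression is $w_d^{-1}s_\beta s_{\beta'}w_d$. The inversions $\delta_j=w_{j-1}^{-1}\beta_j$ have $x_{\delta_j}=v^{k_j}e^\mu$, where $\mu$ is the image of $\ch\beta_1$. The one or two middle inversions give $e^{\ch\gamma}$. The remaining ones give $v^{-k_j}e^{\mu'}$, where $\mu'=-s_\gamma\mu$. We have $\mu+\mu'=\ch\gamma$ in rows 2--8, $\mu=\mu'$ in rows 5--8, and $\mu=\mu'=\ch\gamma$ in rows 9--10. Adding up,
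\[\sum_{\alpha>0,\ s_\gamma\alpha<0}x_\alpha=e^{\ch\gamma}+\sum_{(\lambda,n)\in\mf M_\gamma}[n]e^\lambda .\]
The inversions span an $\ch L$-submodule of $\ch{\mf u}$, and $W_X$ fixes $\rho_L$. So every root of $\ch G_X$ occurs with $n=0$, and $\mf M$ is a true multiset. The reflection $s_\gamma$ changes the signs of the weights of $\mf M_\gamma\subset\mf M$ and permutes the rest of $\mf M$.

\subsection{The representation $S_X$}\label{ss:S}

For $\gamma\in\Delta_X$ let $\cD(\gamma)$ consist of the two colors moved by $\gamma$ in row 1, and of the color of valuation $\ch\gamma/2$ moved by $\alpha_1$ in rows 7 and 8. Otherwise let it be empty. Form a graph with vertex set $\bigcup_\gamma\cD(\gamma)$ and edges the nonempty $\cD(\gamma)$, a singleton being a loop. For every vertex $D$ we have
\begin{equation}\label{axiom}
\br{\gamma,\nu_D}\le0\ \text{ if }D\notin\cD(\gamma);\qquad
\br{\gamma,\nu_D}=1,\ \ s_\gamma\nu_D=-\nu_{D'}\ \text{ if }\cD(\gamma)=\{D,D'\}.
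\end{equation}
For a color of row 1 this is Luna's axiom (A1) \cite{Lun}. For the others it holds because $2\nu_D$ is a simple root of $\ch G_X$.

Call two vertices equivalent if a walk of even length joins them. The valuations in a class $\mathcal C$ are $W_X$-conjugate. Let $V_{\mathcal C}$ be the irreducible module having them as extremal weights, and define
\[S_X=\bigoplus_{\mathcal C}V_{\mathcal C}.\]
Put $\mathcal W[f]=\sum_{w\in W_X}w\bigl(f/\prod_{\ch\Phi_X^+}(1-e^{\ch\gamma})\bigr)$. For antidominant $\theta$ we have $\mathcal W[e^\theta]=\chi_\theta$, the character of $V^\theta$.

\begin{prop}\label{prop:S}
The module $S_X$ is symplectic. Moreover:
\begin{enumerate}
\item $S_X=S_X^+\oplus S_X^-$, where the weights of $S_X^\pm$ lie in $\pm\mf c_X^{\cD}\smallsetminus0$.
\item For $\gamma\in\Delta_X$, the space $S_X^+$ is the direct sum of an $\mf{sl}_{2,\gamma}$-submodule and one line of weight $\nu_D$ for each $D\in\cD(\gamma)$.
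\item $\mathcal W[\chr S_X^+]=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal C'$ be the class of the neighbors of $\mathcal C$; then $V_{\mathcal C'}=V_{\mathcal C}^*$. If $\mathcal C=\mathcal C'$, a closed walk of odd length gives $2\nu_D=\ch\gamma_1-\ch\gamma_2+\dots+\ch\gamma_{2k+1}$. So $\nu_D$ pairs to $1$ with the sum of the positive coroots of $\ch G_X$, and the self-dual module $V_{\mathcal C}$ is symplectic. This proves the first assertion.

In $V_{\mathcal C}$, let $A^+$ be the sum of the extremal lines of weights $\nu_D$, $D\in\mathcal C$, and $A^-$ the sum of those of weights $-\nu_{D'}$, $D'\in\mathcal C'$. By \eqref{axiom}, $f_\gamma A^+\subset A^-$ and $e_\gamma A^-\subset A^+$ for all $\gamma$. Let $V^+$ be generated from $A^+$ by the $e_\gamma$, and $V^-$ from $A^-$ by the $f_\gamma$. Commuting $f_\gamma$ to the right gives $f_\gamma e_{\gamma_1}\cdots e_{\gamma_k}A^+\subset V^+$ for $k\ge1$, and symmetrically for $V^-$. Hence $V^++V^-$ is a submodule, which proves (i).

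Decompose $V_{\mathcal C}$ into irreducibles under $\ch T_X$ and $\mf{sl}_{2,\gamma}$. A summand that meets both $V^+$ and $V^-$ contains a weight vector $s\in V^+$ with $0\ne f_\gamma s\in V^-$. By the same computation $s$ has weight $\nu_D$ for some $D\in\mathcal C$. Then $s$ is extremal, $D\in\cD(\gamma)$, and the summand has dimension two. Two distinct elements of $\cD(\gamma)$ give distinct lines: if their valuations agree, they form a connected component of the graph and are inequivalent. This proves (ii).

Let $\ch\rho_X$ be half the sum of $\ch\Phi_X^+$, and $w\cdot\theta=w(\theta-\ch\rho_X)+\ch\rho_X$. The coefficient of $\chi_\theta$ in $\mathcal W[\chr S_X^+]$ is $\sum_w(-1)^w\dim(S_X^+)_{w\cdot\theta}$. Suppose that $\lambda=w\cdot\theta$ is a weight of $S_X^+$. If $w\neq1$, there is a $\gamma$ with $\br{\gamma,\lambda}\ge2$, and (ii) shows that $s_\gamma\cdot\lambda=\lambda-(\br{\gamma,\lambda}-1)\ch\gamma$ is again a weight of $S_X^+$. By descent, $\theta$ is a weight of $S_X^+$. All the $w\cdot\theta$ then lie in $\mf c_X^{\cD}$, so the coefficient equals the multiplicity of $V^\theta$ in $S_X$. This is zero, since the weights of $V^\theta$ lie in $\mf c_X^{\cD}$, whereas each $V_{\mathcal C}$ has a weight $-\nu_{D'}$.
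\end{proof}

Let $\Theta^+$ be the multiset of pairs $(\mu,r)$ such that $1-v^re^\mu$ is a factor of the denominator of $E^\bullet$. By the table and (ii), $s_\gamma$ carries a submultiset $\Theta_\gamma$, whose weights have sum $\ch\gamma$, to its negative, and permutes the rest of $\Theta^+$. By induction on the length of $w\in W_X$,
\begin{equation}\label{scatter}
\frac{E^\bullet}{wE^\bullet}=(-1)^w\prod_{(\mu,r)\in\Theta_w}\frac{e^\mu-v^r}{1-v^re^\mu},\qquad
\Theta_w=\{(\mu,r)\in\Theta^+: w^{-1}\mu\in-\mf c_X^{\cD}\}.
\end{equation}

\subsection{Orbits on the loop space}

Put $x_\theta=x_0t^\theta$. For $x\in x_0t^\lambda T(\mf o)U(F)$ put $\val x=\lambda$. The Cartan decomposition \cite[Theorem 2.3.5]{SW} says that $X^\bullet(F)$ is the disjoint union of the orbits $x_\theta K$, with $\theta$ antidominant, and that $x_\theta\in X(\mf o)$ if and only if $\theta\in\mf c_X^-$. It holds over $\FF$ because, after localizing $R$, every $\FF$-point of the toroidal compactification in \cite[Theorem 2.2.5]{SW} has a $G(\FF)$-translate in the open cell.

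\begin{lem}\label{lem:iwasawa}
For antidominant $\theta$ we have $x_\theta J=x_\theta B(\mf o)$. If $x\in x_\theta K\cap X^\circ(F)$, then $\val x\in\theta+\mf c_X$, and $\val x=\theta$ only for $x\in x_\theta B(\mf o)$.
\end{lem}

\begin{proof}
Pull back the affine degeneration of $X$ along $t^{-\theta}$. By \cite[Proposition 2.2.4 and Lemma 2.3.9]{SW} this gives a $G$-equivariant $\mf o$-model $\mathscr X$ of $X_F$, with an open subscheme $\mathscr X^\circ\cong X^\circ_{\mf o}$ such that $x_\theta\in\mathscr X^\circ(\mf o)$. This subscheme is the preimage of $T_X$ under a morphism $\mathscr X\to X/\!\!/N$ which sends $x$ to a point of valuation $\val x-\theta$. The set $\mathscr X^\circ(\mf o)$ is stable under $J$ and is a single $B(\mf o)$-orbit. All the assertions follow.
\end{proof}

\section{Radon transforms}\label{s:radon}

\subsection{Borel orbits}

Knop \cite{KnB} defined a transitive action of $W$ on the $B$-orbits of maximal rank in $X^\bullet$. The stabilizer of $X^\circ$ is $W_X\ltimes W_L$, and the weight lattice of $wX^\circ$ is the $w$-translate of that of $X$. So all these orbits have connected stabilizers. For such an orbit $Y=wX^\circ$ and a simple root $\beta$, this leaves three cases.
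\begin{itemize}
\item[(G)] $YP_\beta=Y$. Then $\br{w\chi_0,\ch\beta}=0$, so $w^{-1}\beta$ is a root of $L$.
\item[(U)] $YP_\beta$ consists of two orbits, exchanged by $s_\beta$.
\item[(T)] $YP_\beta$ consists of the open orbit $Y=s_\beta Y$ and two closed orbits $Y^\pm$ of smaller rank.
\end{itemize}
We say that $\beta$ \emph{raises} an orbit $Y$ if $Y$ is not open in $YP_\beta$.

\begin{lem}\label{lem:ranktwo}
Let $G'$ have two simple roots $\alpha,\beta$, with $\br{\beta,\ch\alpha}=-1$. Let $H'\bs G'$ be spherical, with $H'$ connected, and suppose that $\beta$ moves a color. Suppose that $\alpha$ is of type \textup{(U)} for the open Borel orbit, with closed orbit $Y$, and that $(Y,\beta)$ is of type \textup{(T)}. Then one of the orbits $Y^\pm$ is $P_\alpha$-stable.
\end{lem}

\begin{proof}
After passing to a torus cover \cite[Lemma 5.3.3]{SW}, the valuations of the colors are linearly independent. Then $H'\bs G'$ is quasi-affine \cite{KnLV}; let $X'$ be its affine closure. The reflection in $\alpha+\beta$ fixes the open orbit, so $\alpha+\beta\le0$ on the valuation cone. The color $D=\ol Y$ has valuation $\bar{\ch\alpha}$, which is therefore outside this cone.

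Let $f$ be an eigenfunction vanishing exactly on the other colors. The stabilizer of its line is $P_\alpha$. By the local structure theorem \cite{BLV}, $X'_f\cong\Sigma\times U_\alpha$ for an affine spherical $M_\alpha$-variety $\Sigma$. Its open orbit is horospherical, and it has only one Borel-stable divisor. So $\Sigma$ is the affine closure of that orbit, and its boundary is one orbit of codimension two, fixed by $[M_\alpha,M_\alpha]$. This gives a $P_\alpha$-stable Borel orbit $Y'\subset X'_f$ of codimension two.

If $Y'$ were not in $H'\bs G'$, an invariant valuation centered on $\ol{Y'G'}$ would vanish on $f$. It would then be a positive multiple of $\nu_D$, which is impossible. So some simple root raises $Y'$, and it must be $\beta$. The closure of $Y'P_\beta$ is a color meeting $X'_f$, hence equals $D$. Thus $Y'\subset YP_\beta$.
\end{proof}

\begin{lem}\label{lem:path}
In each row of the table, $Y_j=w_jX^\circ$ has codimension $j$. In rows 1--8, $(Y_d,\beta)$ is of type \textup{(T)}, and in rows 2--8 one of the $Y_d^\pm$ is $P_{\beta_d}$-stable. In rows 9--10, $s_\beta Y_d=s_{\beta'}Y_d$ has codimension $d+1$.
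\end{lem}

\begin{proof}
In row 3, $\br{\gamma,\ch\beta_1}>0$, so $\beta_1$ is not a spherical root and $\codim Y_1=1$. In the other rows $\gamma$ is dominant for the Levi subgroup $M$ of its support. The other spherical roots supported in $M$ pair nonpositively with $\gamma$, so they are orthogonal to it. Hence the stabilizer of $X^\circ$ in $W_M$ preserves $\{\pm\gamma\}$.

Let $n(\xi)$ be the number of positive coroots of $M$ that are negative on $\xi$. For $w\in W_M$, the number $\min(n(w\gamma),n(-w\gamma))$ depends only on $wX^\circ$, and a simple reflection changes it by at most one. Any such orbit can be raised to $X^\circ$ by steps of type (U) in $M$. Therefore
\begin{equation}\label{codim}
\ell(w)\ \ge\ \codim wX^\circ\ \ge\ \min(n(w\gamma),n(-w\gamma)).
\end{equation}
Each letter in the reduced expression for $s_\gamma$ increases $n$ by one, starting from $\gamma$ and ending at $-\gamma$. This gives all the stated codimensions. The assertions on the middle steps follow from $s_\gamma X^\circ=X^\circ$.

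In rows 2--6, $\beta$ does not raise $Y_{d-1}$. This is clear for $d=1$, and otherwise follows from \eqref{codim} and $\br{w_{d-1}\gamma,\ch\beta}\ge0$. Also $w_{d-1}^{-1}\beta$ is not a root of $L$. So Lemma \ref{lem:ranktwo} applies, with $\alpha=\beta_d$, to the quotient of $Y_{d-1}P_{\{\alpha,\beta\}}$ by the unipotent radical of this parabolic.

In rows 7--8, let $P_M$ be the standard parabolic with Levi $M$. The quotient of $X^\circ P_M$ by the radical of $P_M$ is the affine quadric in the representation of dimension $2d+3$ \cite{Akh}. Take coordinates $z_1,z_2,\dots$ in decreasing order of weight. Then $Y_d$ is dense in $z_1=\dots=z_d=0$, and $Y_d^\pm$ are the two components of $z_1=\dots=z_{d+1}=0$. Both are $P_{\beta_d}$-stable.
\end{proof}

\subsection{Functional equations}

Let $\Phi$ be a compactly supported $J$-invariant function on $X^\bullet(F)$. For $Y$ of maximal rank and $y\in Y(\FF)$ put
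\[R_Y(g)=\sum_{\lambda\in\ch\Lambda}(\eta/\delta)^{\frac12}(t^\lambda)\,x^\lambda\int_{N_y(F)\bs N(F)}\Phi(ynt^\lambda g)\,dn ,\]
where the $x^\lambda$ are formal exponentials. Unipotent orbits in $X$ are closed, so the integrals converge. They do not depend on $y$.

Let $\delta_y$ be the absolute value of the determinant of $B_y$ on its Lie algebra. The series $R_Y(g)$ is killed by the prime ideal $\mf p_Y\subset\CC[\ch\Lambda]$ generated by the elements $x^\lambda-(\eta\delta)^{-1/2}\delta_y(t^\lambda)$, for $\lambda$ a cocharacter of the image of $B_y$ in $T$. We regard it as an element of the space of all series killed by $\mf p_Y$, tensored with the fraction field of $\CC[\ch\Lambda]/\mf p_Y$. For $Y=X^\circ$ the quotient map is $x^\lambda\mapsto v^{\br{2\rho_L,\lambda}}e^{\bar\lambda}$. Keeping one term for each $\bar\lambda$ identifies $R_{X^\circ}(1)$ with $\cZ(\Phi)$. Series supported in a translate of $\mf c_X$ inject into the localization.

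The function $R_Y$ is a $J$-fixed vector of an unramified principal series, with coefficients in this space. Let $T_w$ be the standard intertwining operators. On $J$-fixed vectors they are matrices whose only denominators are the $1-x^{\ch\alpha}$ \cite{Cas}. Put
\[\bc_\alpha=\frac{1-v^2x^{\ch\alpha}}{1-x^{\ch\alpha}},\qquad\msf K_\beta=\bc_\beta^{-1}\,s_\beta\circ T_{s_\beta},\]
where $s_\beta$ acts on the coefficients. The $\msf K_\beta$ fix the spherical vector and define a semilinear action $w\mapsto\msf K_w$ of $W$. In cases (U) and (T), $x^{\ch\beta}$ is not constant modulo $\mf p_Y$, so $\msf K_\beta R_Y$ is defined.

In case (T), choose $y^\pm\in Y^\pm(\FF)$, and cocharacters $\sigma^\pm$ of $B_{y^\pm}$ whose images $\nu^\pm\in\ch\Lambda$ pair to $1$ with $\beta$. Put
\[a_\pm=(\eta\delta)^{\frac12}(t^{\nu^\pm})\,\delta_{y^\pm}(\sigma^\pm(t))^{-1}x^{\nu^\pm},\qquad
z_Y=\frac{1-a_+a_-}{(1-a_+)(1-a_-)} .\]
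Modulo $\mf p_Y$ these are independent of the choices. Taking $\sigma^-$ conjugate to the inverse of $\sigma^+$ gives $a_+a_-=v^2x^{\ch\beta}$.

\begin{lem}\label{lem:FE}
In case \textup{(U)}, with $Y$ open and $Y'$ closed, $R_Y=\bc_\beta\msf K_\beta R_{Y'}$. In case \textup{(T)}, $z_Y^{-1}R_Y$ is fixed by $\msf K_\beta$.
\end{lem}

\begin{proof}
Both identities can be checked on each coset $M_\beta(F)\dot w$ separately. Integrating first over the $U_\beta$-orbit of $y$, we obtain an Iwahori-invariant function $\phi$ on $M_\beta(F)$. It transforms by a character under the image $S$ in $M_\beta$ of the stabilizer of $y$ in $P_\beta$. It suffices to treat $\phi$ supported on one double coset, provided that a fixed Laurent polynomial clears all denominators. Indeed, each coefficient of the cleared identity is a finite linear relation among integrals, and each integral meets finitely many double cosets.

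In case (U), start from $y'\in Y'$ and take $y=y'\dot s_\beta$. The function $\phi$ attached to $y'$ is already the integral defining $R_{Y'}$. The integral defining $R_Y$ is $\int\phi(\dot s_\beta nm)\,dn$ over the root subgroup, which is the intertwining integral. The denominator is $1-x^{\ch\beta}$.

In case (T), $S$ is a split torus and $\phi$ transforms by $\xi=\delta_{P_\beta}/\delta_{y^\pm}$. The complement of the open Borel orbit in $S\bs M_\beta$ consists of two disjoint smooth divisors. So the remaining integral is a sum of Tate integrals, with denominators $1-a_\pm$. It defines an $M_\beta(F)$-morphism from the compact induction of $\xi$ to a principal series. For a generic parameter such a morphism is unique up to a scalar: $S(F)$ has one open orbit on $\mathbb P^1(F)$, and its two fixed points support no equivariant functional.

It is therefore enough to test the function $\phi$ equal to $\xi(s)$ on $sM_\beta(\mf o)$, for $s\in S(F)$, and to zero elsewhere. Modulo $S\cap Z(M_\beta)$, its support is an apartment of the tree, neither end of which is fixed by $B$. The vertices $\sigma^\pm(t)^n$, $n\ge0$, lie on the horocycles of $n\nu^\pm$. So the image of $\phi$ is the spherical vector times $1+\sum_{n\ge1}(a_+^n+a_-^n)=z_Y$.
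\end{proof}

\begin{prop}\label{prop:FE}
The vector $R_{X^\circ}/\bc_PE^\bullet$ is fixed by $\msf K_w$ for all $w\in W_X$.
\end{prop}

\begin{proof}
For $\gamma\in\Delta_X$ put
\[\zeta_\gamma=\frac{1-v^2e^{\ch\gamma}}{\prod_{(\lambda,n)\in\mf M_\gamma}(1-v^{-n}e^\lambda)\prod_{D\in\cD(\gamma)}(1-ve^{\nu_D})}.\]
By \eqref{defM}, $\bc_PE^\bullet$ is the same expression with products over all of $\ch\Phi_X^+$, $\mf M$ and $S_X^+$. So $\bc_PE^\bullet/\zeta_\gamma$ is $s_\gamma$-invariant, and we have to show that $\msf K_{s_\gamma}$ fixes $R_{X^\circ}/\zeta_\gamma$.

In row 1 the groups $[L,L]$ and $[M_\beta,M_\beta]$ commute, so $\delta_{y^\pm}=|e^{2\rho_L}|$. The $\bar\nu^\pm$ are the valuations of the two colors. Thus $a_\pm=ve^{\nu_{D^\pm}}$ and $z_{X^\circ}=\zeta_\gamma$.

In rows 2--8 put $\alpha=\beta_d$, and let $Y_d^+$ be $P_\alpha$-stable. The stabilizer of $y^+$ in $P_\alpha$ surjects onto $\mathrm{PGL}_2$, so it contains a subgroup of type $A_1$. The coroot of this subgroup maps to $\ch\alpha$, and has weight $2$ on $\det\mathrm{Lie}\,B_{y^+}$. Taking its inverse for $\sigma^+$ gives $a_+=v^2x^{-\ch\alpha}$ and $a_-=x^{\ch\alpha+\ch\beta}$. By Lemmas \ref{lem:path} and \ref{lem:FE}, $R_{X^\circ}=\prod_j\bc_{\delta_j}\cdot\msf K_{w_d^{-1}}R_{Y_d}$. Hence $\msf K_{s_\gamma}$ fixes $R_{X^\circ}/\zeta$, where
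\[\zeta=\prod_{j=1}^d\frac{1-v^{k_j+2}e^\mu}{1-v^{k_j}e^\mu}\cdot\frac{1-v^2e^{\ch\gamma}}{(1-v^{k_d+2}e^\mu)(1-v^{-k_d}e^{\mu'})}.\]

In rows 9--10, $R_{Y_d}=\bc_\beta\msf K_\beta R_{Y'}=\bc_{\beta'}\msf K_{\beta'}R_{Y'}$ with $Y'=s_\beta Y_d$, and $\bc_\beta\equiv\bc_{\beta'}$ modulo $\mf p_{Y_d}$. So $\msf K_\beta\msf K_{\beta'}$ fixes $R_{Y_d}/\bc_\beta$. We reach the same conclusion, with the last fraction in $\zeta$ replaced by $(1-v^2e^{\ch\gamma})/(1-e^{\ch\gamma})$.

With the values of $k_j$ in the table, the product telescopes to $\zeta=\zeta_\gamma$ in every row.
\end{proof}

\subsection{The transform of an orbit}

For antidominant $\theta$ put $\varphi_\theta=v^{-\br{\kappa,\theta}}1_{x_\theta K}$.

\begin{prop}\label{prop:mac}
We have $\cZ(\varphi_\theta)=\bc_PE^\bullet P_\theta$, where
\[P_\theta=b_\theta\sum_{w\in W_X}w\Bigl(\frac{e^\theta}{E^\bullet}\Bigr)=b_\theta\,\mathcal W\Bigl[e^\theta\prod_{(\mu,r)\in\Theta^+}(1-v^re^\mu)\Bigr]\]
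and $b_\theta$ is $\mathrm{vol}(x_\theta K)/\mathrm{vol}(x_\theta J)$ times a constant independent of $\theta$. Moreover:
\begin{enumerate}
\item The coefficients of $P_\theta$ are rational functions of $v$ that do not depend on $\FF$. We have $P_\theta=\chi_\theta+O(v)$ and $P_0=1+O(v^2)$.
\item The series $E^\bullet P_\theta$ is supported in $\theta+\mf c_X^{\cD}$. Its only term with antidominant exponent is $e^\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\Phi=v^{-\br{\kappa,\theta}}1_{x_\theta J}$. By Lemma \ref{lem:iwasawa}, $R_{X^\circ}(1)=e^\theta$, and $R_Y(1)=0$ for $Y\ne X^\circ$. For a $J$-fixed vector $f$ in a principal series with all $x^{\ch\alpha}\ne1$, Casselman's formula \cite[\S4]{Cas} reads
\[\Bigl(\sum_{w\in W}q^{-\ell(w)}\Bigr)\int_Kf(k)\,dk=\sum_{w\in W}\Bigl(\prod_{\alpha>0,\ w\alpha>0}\bc_\alpha\Bigr)T_wf(1).\]
Apply it to $f=R_{X^\circ}$. For a simple root $\beta$ of $L$, $f$ is left invariant under $[M_\beta,M_\beta](F)$ and $\bc_{-\beta}=0$, so $T_{s_\beta}f=0$. Only those $w$ remain which keep the simple roots of $L$ positive. The term of such a $w$ is $w^{-1}\bigl(\prod_{\alpha>0}\bc_\alpha\cdot\msf K_wf(1)\bigr)$. A reduced word for $w$ meets no step of type (G), so $\msf K_wf$ is a multiple of $R_{wX^\circ}$, and the term vanishes unless $w\in W_X$. Proposition \ref{prop:FE} now gives the formula.

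By Lemma \ref{lem:iwasawa}, $\cZ(\varphi_\theta)$ is supported in $\theta+\mf c_X$ and has coefficient $1$ at $\theta$. The same is then true of $P_\theta$. Hence $b_\theta^{-1}$ is the coefficient of $e^\theta$ in $\mathcal W[e^\theta\prod(1-v^re^\mu)]=\chi_\theta-v\,\mathcal W[e^\theta\chr S_X^+]+O(v^2)$. Together with Proposition \ref{prop:S}(iii), this proves (i).

By \eqref{scatter}, every exponent $\lambda$ of $E^\bullet P_\theta$ is $w\theta$ plus a sum of weights of $\Theta_w$, for some $w$. This gives the support. The linear form $\kappa-w\kappa$ is positive on the weights of $\Theta_w$. It is nonnegative on $w\theta$, and zero there only if $w\theta=\theta$. It is nonpositive on antidominant elements. So an antidominant $\lambda$ equals $\theta$.
\end{proof}

\section{Models for the arc space and duality}\label{s:models}

In this section the intersection complex of an irreducible variety is generically the constant sheaf in degree zero. We put $C=\mathbb P^1$.

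\subsection{A graded IC function}

The branches of an arc space can have different dimensions, and duality requires us to keep track of them. Let $Q$ be an affine variety with a volume form $\omega$ on a smooth dense open subset $Q^\bullet$. For $x\in Q(\mf o)\cap Q^\bullet(F)$, the tangent space to the arc space is the lattice $\mathcal T_x=\mathrm{Hom}(x^*\Omega_Q,\mf o)$. Let $j(x)$ be the valuation of $\omega$ on a basis of $\mathcal T_x$. Choose a finite-dimensional formal model $(Y,y)$ at $x$, with geometric irreducible components $Y_i$. Put $d_i=\dim Y_i-\dim T_yY-j(x)$ and
\[\Phi_Q(x;u)=\sum_{d}u^d\tr\Bigl(\Fr,\bigoplus_{d_i=d}\IC_{Y_i,y}\Bigr).\]
By the proof of \cite[Proposition 1.2]{BNS}, any two models become \'etale-locally isomorphic after multiplication by affine spaces. So $\Phi_Q$ is well defined. It is multiplicative for products, and $\Phi_X(\,\cdot\,;1)=\Phi_0$.

Suppose that a connected group $A$ acts on $Q$, with $\omega$ as an eigenform and with an open orbit $Q^\circ\cong A$. Let $\cY$ be the space of maps $C\to Q/A$ landing generically in the point $Q^\circ/A$, and assume it is a scheme locally of finite type. A point $y\in\cY(\FF)$ is a family of classes $x_c\in(Q(\mf o_c)\cap Q^\circ(F_c))/A(\mf o_c)$, almost all trivial, indexed by the closed points of $C$. Let $m_c$ be the valuation of $\omega$ on the lattice $x_c\cdot\mathrm{Lie}\,A(\mf o_c)$, and $m(y)=\sum_cm_c\deg c$. This is the degree of a line bundle, so it is locally constant on $\cY$.

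\begin{lem}\label{lem:product}
Let $\cY_i$ be the geometric irreducible components of $\cY$. Then
\[\sum_du^{d-m(y)}\tr\Bigl(\Fr,\bigoplus_{\dim\cY_i=d}\IC_{\cY_i,y}\Bigr)=\prod_c\Phi_Q(x_c;u^{\deg c}),\]
where each factor is computed over the residue field of $c$.
\end{lem}

\begin{proof}
We use Drinfeld's argument \cite[\S4]{Dr}, as in \cite[Proposition 8.2.5]{SW}. A deformation of $y$ over an Artinian ring is canonically trivial away from the finitely many points where $x_c$ is nontrivial. By Beauville--Laszlo gluing, the product of the formal neighborhoods of these arcs is a torsor over the formal neighborhood of $y$, under the formal group of $\prod_cA(\mf o_c)$. This group is formally smooth, so $(\cY,y)$ is a formal model of the product. Its tangent space is $\bigoplus_c\mathcal T_{x_c}/x_c\cdot\mathrm{Lie}\,A(\mf o_c)$, of dimension $m(y)-\sum_cj(x_c)\deg c$. Comparison with a product of Weil restrictions of models of the $x_c$ gives the formula.
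\end{proof}

Take first the affine closure $\ol{G/U}$, with its $G$-invariant volume form and $A=U^-\times L$. Then $\cY$ is the parabolic Zastava space of \cite{BFGM}, in which the maps to $G/U$ are dense. At such maps $\cY$ is smooth of dimension $m$, so $\Phi_U:=\Phi_{\ol{G/U}}$ is independent of $u$. In terms of functions, \cite[Theorem 1.12]{BFGM} says that $l\mapsto\delta_P^{1/2}(l)\Phi_U(lU)$, on $L(F)$, has Satake transform $\sum_iq^{-i}\chr\Sym^i\ch{\mf u}$. Let $\bar l\in\ch\Lambda_X$ be the valuation of the image of $l$ in $T_X(F)$. Evaluating on the character $l\mapsto e^{\bar l}$ gives
\begin{equation}\label{bfgm}
\sum_{l\in L(\mf o)\bs L(F)}\delta_P^{\frac12}(l)\,\Phi_U(lU)\,e^{\bar l}=\prod_{\alpha\in U}(1-v^2x_\alpha)^{-1}.
\end{equation}

\subsection{A compact model}

By \eqref{hyp} we can choose a section $T_X\to T$. From now on let
\[Q=X\times\ol{G/U},\qquad A=G\times T_X,\qquad(x,p)\cdot(g,a)=(xg,g^{-1}pa).\]
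The orbit $Q^\circ$ of $(x_0,1)$ is open and free. The function $f(x,p)=f_0(xp)$ is a regular $A$-eigenfunction on $Q$. Inside $X\times G/U$ we have $Q^\circ=\{f\ne0\}$. The same holds in $Q$, because $Q^\circ$ is affine and the boundary of $G/U$ has codimension at least two. For $\lambda\in\mf c_X$ let $\cY^\lambda\subset\cY$ be the locus where the valuations of the $T_X$-coordinates add up to $\lambda$. Characters of $G$ are invertible on $\ol{G/U}$, so $m=\br{\kappa,\lambda}$ on $\cY^\lambda$.

\begin{lem}
The space $\cY^\lambda$ is a projective scheme.
\end{lem}

\begin{proof}
We follow \cite[Lemma 4.1.2]{SW}. A point of $\cY^\lambda$ determines the divisor $D$ of $f$, of degree $\br{\chi_0,\lambda}$, and an $A$-bundle trivialized away from $D$. This maps $\cY^\lambda$ to the Beilinson--Drinfeld Grassmannian of $A$. That the trivialization extend to a section of the associated $Q$-bundle is a closed condition \cite[Lemma 3.7.3]{SW}. So is the condition that the divisor of $f$ then be $D$. Thus the map is a closed embedding. Since $\FF[A]=\FF[Q][f^{-1}]$, the poles of the trivialization are bounded by a fixed multiple of $D$. As $A$ is reductive, the lemma follows.
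\end{proof}

We now use all finite extensions of $\FF$ together. Let $\mathbf W=\mathbb Z[\CC^\times]$ be the Grothendieck ring of Frobenius modules, with the duality $[\zeta]\mapsto[\zeta^{-1}]$. We write $v$ also for $[q^{-1/2}]$. An element $a$ is determined by its traces $a_n$ of $\Fr^n$. We write $a=O(v^k)$ if $|a_n|=O(q^{-kn/2})$; for $a\in\mathbf W$ this means that every $\zeta$ occurring in $a$ has $|\zeta|\le q^{-k/2}$. Consequently,
\begin{equation}\label{KL}
\text{a self-dual element of $\mathbf W$ which is $O(v)$ is zero.}
\end{equation}
These notions apply coefficientwise to $\mathbf W[u^{\pm1}][\![\mf c_X]\!]$. Let $\Exp$ take sums to products and $[\zeta]u^je^\lambda$ to $(1-[\zeta]u^je^\lambda)^{-1}$. It is a bijection from series with constant term $0$ to series with constant term $1$, and it commutes with duality.

\begin{prop}\label{prop:dual}
Put $\Psi=\Phi_X(\,\cdot\,;uv)$. Then $\cZ(\Psi)=\bc_PE^\bullet\Exp(v\Xi)$, for a self-dual series $\Xi$.
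\end{prop}

\begin{proof}
On $\cY^\lambda$ consider the graded complex $\mathcal I=\bigoplus_iu^{\dim\cY_i-\br{\kappa,\lambda}}\IC_{\cY_i}(\frac12\dim\cY_i)$. Let $\ol\cZ$ be the generating series of its cohomology on the fibers where $D$ is supported at $0$. By Lemma \ref{lem:product},
\[\ol\cZ=\sum_\lambda v^{\br{\kappa,\lambda}}e^\lambda\sum_{g\in G(F)/K}\Psi(x_0g)\,\Phi_U(g^{-1}t^\lambda U)=\cZ(\Psi)\prod_{\alpha\in U}(1-v^2x_\alpha)^{-1}.\]
For the second equality, write $g=t^\lambda l^{-1}n$ with $l\in L(\mf o)\bs L(F)$ and $n\in U(F)/U(\mf o)$, and use \eqref{bfgm}.

Write $\ol\cZ=\Exp(v\Xi_1)$. By the trace formula and Lemma \ref{lem:product}, the series $\sum_\lambda[R\Gamma(\cY^\lambda,\mathcal I)]e^\lambda$ is the Euler product of $\ol\cZ$ over the closed points of $\mathbb P^1$. The formula for the zeta function of $\mathbb P^1$ evaluates it as
\[\Exp\bigl((1+v^{-2})v\,\Xi_1\bigr)=\Exp\bigl((v+v^{-1})\Xi_1\bigr).\]
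This series is self-dual by Poincar\'e duality on the projective varieties $\cY_i$. Since $v+v^{-1}$ is not a zero divisor in $\mathbf W$, the series $\Xi_1$ is self-dual.

On the other hand, \eqref{defM} and the identity $v^{-n}+v^2[n]=v[n+1]$ give
\[\bc_PE^\bullet\prod_{\alpha\in U}(1-v^2x_\alpha)^{-1}=\Exp(v\Xi_2),\qquad\Xi_2=\chr S_X^++\sum_{(\mu,n)\in\mf M}[n+1]e^\mu .\]
The series $\Xi_2$ is self-dual, and $\Xi=\Xi_1-\Xi_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}

For $\theta\in\mf c_X^-\smallsetminus0$, let $y_\theta\in\cY^\theta$ be the point given by the arc $(x_\theta,1)$ at $0\in C$. The translations of $C$ act on $\cY^\theta$, and the orbit of $y_\theta$ is a curve. Every component through $y_\theta$ contains this curve. Let $\mathcal E$ be the set of $\theta$ for which its closure is a component. For such $\theta$ it is the only component through $y_\theta$, and $\Phi_0(x_\theta)=1$.

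On a component of dimension $d\ge2$, the stalks of $\IC$ are constant along the curve. By the support condition they lie in degrees $\le d-2$, and by purity they have weights $\le d-2$ \cite{BBDG}. Write $\Psi=\sum_{\theta\in\mf c_X^-}\Psi_\theta\varphi_\theta$. Then $\Psi_0=1$, and for $\theta\neq0$ the coefficient $\Psi_\theta$ is the trace on $\mathcal I_{y_\theta}$. Therefore
\[\Psi_\theta=u^{1-\br{\kappa,\theta}}v\ \text{ for }\theta\in\mathcal E,\qquad\Psi_\theta=O(v^2)\ \text{ for the other }\theta\ne0 .\]
Propositions \ref{prop:mac}(i) and \ref{prop:dual} give
\[\Exp(v\Xi)=\sum_\theta\Psi_\theta P_\theta=1+v\sum_{\theta\in\mathcal E}u^{1-\br{\kappa,\theta}}\chi_\theta+O(v^2),\]
each coefficient being a finite sum. By induction on the degree $\chi_0$, we get $\Xi=\sum_{\mathcal E}u^{1-\br{\kappa,\theta}}\chi_\theta+O(v)$. The error term is self-dual, so it vanishes by \eqref{KL}. Setting $u=v^{-1}$, we obtain
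\begin{equation}\label{almost}
\cZ(\Phi_0)=\bc_PE^\bullet\prod_{\theta\in\mathcal E}\prod_{\mu\in V^\theta}(1-v^{\br{\kappa,\theta}}e^\mu)^{-1}.
\end{equation}
By Proposition \ref{prop:mac}(ii), $v^{\br{\kappa,\theta}}\Phi_0(x_\theta)$ is the coefficient of $e^\theta$ in $\cZ(\Phi_0)/\bc_P$. It remains to show that $\mathcal E=\Dsat$.

Let $\theta\in\Dsat$. The maps to $(X\times G/U)/A=X/T_XU$ form an open neighborhood of $y_\theta$. A geometric point of it is given by arcs $x_c\in x_{\theta_c}G(\mf o_c)$ with $\sum_c\val x_c=\theta$. By Proposition \ref{prop:mac}(ii), $\val x_c\in\theta_c+\mf c_X^{\cD}$. The definition of $\Dsat$ forces $\val x_c=\theta_c$ for all $c$, with only one $\theta_c$ nonzero. By Lemma \ref{lem:iwasawa} the point is determined by that $c$. So the neighborhood is a curve, and $\theta\in\mathcal E$.

For the converse, consider the monomials $v^re^\mu$ in the factors of $\cZ(\Phi_0)/\bc_P$, as given by \eqref{almost}. Those in the numerator have $r<\br{\kappa,\mu}$. Those in the denominator have $r\le\br{\kappa,\mu}$. For $(\mu,n)\in\mf M$ this holds because $\br{\kappa,\mu}-n=\br{2\rho,\ch\alpha}\geq2$ whenever $x_\alpha=v^{-n}e^\mu$.

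Equality is attained by a factor of weight $\theta$ for each $\theta\in\mathcal E$, and by a factor of weight $\nu_D$ for each color $D$. Indeed, a color of row 1 gives a weight of $S_X^+$. Any other color is moved by a simple root $\alpha\notin\Delta_X$, and $x_\alpha$ is the lowest term of a string $[n]e^{\nu_D}$ with $n+2=\br{\kappa,\nu_D}$. Among the strings that begin at simple roots, the roots of $\ch G_X$ use up only those of row 1, and one of the two equal strings for each $D_2$. So $(\nu_D,n)\in\mf M$.

It follows that $\Phi_0(x_\theta)$ is a polynomial in $v^{-1}$, the same over all extensions of $\FF$. Its constant term is at least the number of ways of writing $\theta$ as a sum of valuations of colors and elements of $\mathcal E$. By induction on $\chi_0$, every element of $\mf c_X^-$ is a sum of valuations of colors and elements of $\Dsat$. For $\theta\in\mathcal E\smallsetminus\Dsat$ the constant term would thus be at least $2$, contradicting $\Phi_0(x_\theta)=1$. \qed

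\subsection{Proof of Corollary \ref{cor:planch}}\label{ss:planch}

On the compact torus, $|E^\bullet|^2$ is $W_X$-invariant by \eqref{scatter}. Proposition \ref{prop:mac} therefore gives
\[\int E^\bullet P_{\theta'}\,\ol{E^\bullet P_\theta}\,d\chi=|W_X|\,b_\theta\int E^\bullet P_{\theta'}e^{-\theta}d\chi=|W_X|\,b_\theta\,\delta_{\theta,\theta'} .\]
Since $\mathrm{vol}(x_\theta J)=v^{2\br{\kappa,\theta}}\mathrm{vol}(x_0J)$, the number $\|\varphi_\theta\|^2$ is proportional to $b_\theta$. So the Hecke-equivariant map $\Phi\mapsto\cZ(\Phi)/\bc_P$ is an isometry on $K$-invariant functions, up to a constant.

Grade by the $W_X$-average of $\chi_0$, which is positive on $\mf c_X^-\smallsetminus0$. Each graded piece of $\Phi_0$ has compact support. By hypothesis the expansion of $E_X/E^\bullet$ converges uniformly on the compact torus, so the transforms of the partial sums converge to $E_X$ in $L^2$. \qed

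\section{Normality of the crystal}\label{s:crystal}

We now work under the hypotheses of Theorem \ref{thm:SW}, over an algebraically closed field until \S\ref{ss:frob}. The relations \eqref{axiom} hold by \cite[\S2.1.1]{SW}, so $S_X$ is defined. By \cite[Lemmas 5.3.3 and 7.1.8]{SW}, in proving (i) we may assume that $X$ is the affine closure of $X^\bullet=H\bs G$ and that $\mf c_X$ is freely generated by the colors. The group $H$ is smooth and connected \cite[Lemma 2.3.12]{SW}.

\subsection{Strings}

Let $\msf S^\lambda$ be the $N(F)$-orbit of $t^\lambda$ in the affine Grassmannian, and let $\len$ be the linear form equal to $1$ on every color. For $\lambda\ne0$, the variety $\{g\in\msf S^\lambda:x_0g\in X^\bullet(\mf o)\}$ has dimension at most $\frac12(\len\lambda-1)$. Its components of that dimension are the elements of weight $\lambda$ of $\mB_X^+$. Adding their formal duals $\msf b^\vee$ gives the self-dual seminormal crystal $\mB_X$. We use the following facts from \cite[Theorem 7.1.9]{SW}.
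\begin{itemize}
\item[(a)] The set of weights of $\mB_X$ is that of $S_X$.
\item[(b)] Each weight in $W\nu_D$ has multiplicity one. We write $\msf b_D$ for the element of weight $\nu_D$.
\item[(c)] Every element of $\mB_X^+$ can be lowered to some $\msf b_D$.
\end{itemize}

Fix a simple root $\alpha$. Let $p:\Gr_{P_\alpha}\to\Gr_{M_\alpha}$ be the projection, and $H_\alpha=H\cap P_\alpha\cong\mathbb G_m$. By \cite[Proposition 7.2.4 and \S7.2.5]{SW}, the $\alpha$-strings of $\mB_X$ are as follows. There are two exceptional strings $\{\msf b_D^\vee,\msf b_{D'}\}$, where $\cD(\alpha)=\{D,D'\}$. Up to duality, each of the others begins at an element $\msf b\subset p^{-1}(t^\theta)$ with $\br{\alpha,\theta}\le0$, and every such element begins a string. The members of that string are the closures of
\begin{equation}\label{string}
H_\alpha(\mf o)\,\msf b\cap\msf S^{\theta+j\ch\alpha},\qquad0\le j\le-\br{\alpha,\theta}.
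\end{equation}
Indeed, the fibers of $p$ are identified there by means of $H_\alpha(F)$, and the open subset $H_\alpha(\mf o)t^\theta$ of $\Gr_{M_\alpha}^\theta$ meets each of its Mirkovi\'c--Vilonen cycles.

For antidominant $\xi$, the Mirkovi\'c--Vilonen (MV) cycles are the components of the $\msf S^\lambda\cap\Gr_G^\xi$. They have dimension $\br{\rho,\lambda-\xi}$ \cite{MV}, and they form the crystal of $V^\xi$ \cite{BG}. Its $\alpha$-strings are given by \eqref{string} with $P_\alpha(\mf o)$ in place of $H_\alpha(\mf o)$.

\subsection{Dominant colors}

\begin{prop}\label{prop:dominant}
If $\nu=\nu_D$ is dominant, the connected component of $\msf b_D^\vee$ in $\mB_X$ is isomorphic to the crystal of $V^{-\nu}$.
\end{prop}

\begin{proof}
Choose $\alpha$ with $D\in\cD(\alpha)$. The group $H_\alpha$ fixes a point of $P_\alpha/B$ whose $H$-orbit corresponds to $D$. Let $\sigma:\mathbb G_m\cong H_\alpha$ be the cocharacter that maps to $\nu$ through the corresponding Borel subgroup \cite[Remark 2.1.3]{SW}. The $H$-conjugacy class of $\sigma$ does not depend on $\alpha$. So neither does the orbit
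\[\msf E=H(\mf o)\,\sigma(t)^{-1}\subset\Gr_G^{-\nu}.\]
Clearly $x_0\msf E\subset X^\bullet(\mf o)$.

We first find an equation for $\msf E$. The weights of $\sigma$ on $\mathrm{Lie}\,H/\mathrm{Lie}\,H_\alpha\cong\mf g/\mf p_\alpha$ are the $-\br{\beta,\nu}$, for $\beta\ne\alpha$ a positive root. They are nonpositive, so $H$ lies in the parabolic $Q^-$ on whose Lie algebra $\sigma$ has nonpositive weights. Let $U^-$ be its unipotent radical. Then $H=(H\cap U^-)\rtimes Z_H(\sigma)$, and $H\cap U^-$ is smooth and connected, of codimension one in $U^-$. It is therefore the kernel of a homomorphism $\psi:U^-\to\mathbb G_a$, which has weight $-1$ under $\sigma$.

As $HB$ is open, we may choose $T\subset B\cap Q^-$. Then $\sigma=n\nu n^{-1}$ for some $n\in U^-$, and $\psi$ has weight $-1$ under $\nu$ as well. Since $H\cap B=1$, we have $n\notin H$; normalize $\psi(n)=1$. The stabilizer of $t^{-\nu}$ in $U^-(\mf o)$ has image $t\mf o$ under $\psi$. So $\bar\psi(ut^{-\nu})=\psi(u)\bmod t$ defines a function on the open subset $U^-(\mf o)t^{-\nu}$ of $\Gr_G^{-\nu}$, and
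\[\msf E=(\ker\psi)(\mf o)\,nt^{-\nu}=\{\bar\psi=1\}.\]

Let $\msf z$ be an MV cycle of weight $\lambda$ that meets $\msf E$. It is stable under $\nu(\mathbb G_m)$, so its open subset $\{\bar\psi\ne0\}$ is isomorphic to $\mathbb G_m\times(\msf z\cap\msf E)$. Thus $\msf z\cap\msf E$ is irreducible, of dimension $\br{\rho,\lambda+\nu}-1=\frac12(\len\lambda-1)$. Its closure is an element $\iota(\msf z)$ of $\mB_X^+$. For the lowest cycle $\msf z_{\min}=\{t^{-\nu}\}$, put $\iota(\msf z_{\min})=\msf b_D^\vee$.

Let $\msf z_0,\dots,\msf z_r$ be a string of MV cycles for an arbitrary simple root $\alpha$, with $\msf z_0$ lowest. If $\msf z_0$ meets $\msf E$, then the sets \eqref{string} formed from $\msf z_0\cap\msf E$ are nonempty, and lie in the $\msf z_j\cap\msf E$. Hence every $\msf z_j$ meets $\msf E$, and the $\iota(\msf z_j)$ form a string.

Suppose instead that $\msf z_0=\msf z_{\min}$. If $D\in\cD(\alpha)$, then $r=1$, and $\msf z_1=P_\alpha t^{-\nu}\smallsetminus\{t^{-\nu}\}$ contains the point $\sigma(t)^{-1}\in\msf E$ attached to $\alpha$. Its image has weight $\ch\alpha-\nu=\nu_{D'}$, so we obtain an exceptional string. If $D\notin\cD(\alpha)$, then $\br{\alpha,\nu}=0$ and $\nu-\ch\alpha\notin\pm\mf c_X$. So both $\{\msf z_{\min}\}$ and $\{\msf b_D^\vee\}$ are strings.

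Every cycle other than $\msf z_{\min}$ is a non-lowest member of some string. By induction on the weight, all of them meet $\msf E$. Thus $\iota$ is defined everywhere and commutes with the Kashiwara operators, and its image is a connected component. Finally, if $\iota(\msf z)=\iota(\msf z')$, operators that lower $\msf z$ to $\msf z_{\min}$ also lower $\msf z'$ to $\msf z_{\min}$. So $\iota$ is injective.
\end{proof}

\subsection{Proof of Theorem \ref{thm:SW}(i)}

A finite crystal is normal, that is, the crystal of a representation, if its restrictions to all Levi subalgebras of semisimple rank two are normal \cite[Proposition 2.4.4]{KKMMNN}. The restriction of $\mB_X$ to a Levi is the union of the crystal of the corresponding homogeneous Levi variety with crystals of MV cycles and their duals \cite[Proposition 7.2.4 and Remark 7.2.6]{SW}. In proving normality we may therefore suppose that $G$ has two simple roots.

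By (c) and duality, it suffices to consider the component of an exceptional string $\{\msf b_D^\vee,\msf b_{D'}\}$, with $\cD(\alpha)=\{D,D'\}$. If $\nu_D$ or $\nu_{D'}$ is dominant, Proposition \ref{prop:dominant} applies to this component or to its dual.

Otherwise the other simple root $\beta$ is negative on both $\nu_D$ and $\nu_{D'}$. The two values add up to $\br{\beta,\ch\alpha}$, so they are $-1,-1$ in type $B_2$, or $-1,-2$ in type $G_2$. There are then four colors, and their valuations are distinct modulo the coroot lattice. By (a), the weights of $\mB_X$ congruent to $\nu_{D'}$ are those of a single irreducible module. Up to a central character, it is the minuscule module of dimension $4$, or the module of dimension $7$.

By (b) these weights have multiplicity one in $\mB_X$, except possibly for the central weight $\mu$ in type $G_2$. Dualizing if necessary, suppose $\mu\in\mf c_X$. By (c), an element $\msf b$ of weight $\mu$ can be lowered. Since $\ch\alpha$ is long, $\mu-\ch\alpha$ is not a weight. So $\tilde f_\beta\msf b$ is the unique element of weight $\mu-\ch\beta$, and $\msf b$ is unique too. A seminormal crystal without multiplicities is determined by its weights. This proves normality.

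Return to arbitrary rank. Two colors are congruent modulo the coroot lattice exactly when they are equivalent in the sense of \S\ref{ss:S}. By (a), the part of $\mB_X$ in the congruence class of $\mathcal C$ has the same weights as $V_{\mathcal C}$. It therefore has a component isomorphic to the crystal of $V_{\mathcal C}$. By (b), these components contain all the $\msf b_D$ and $\msf b_D^\vee$. By (c) there are no others, so $\mB_X$ is the crystal of $S_X$. \qed

\subsection{Proof of Theorem \ref{thm:SW}(ii)}\label{ss:frob}

Now let $X$ be an arbitrary affine embedding defined over $\FF$. The description of the strings shows that $\Fr$ acts on $\mB_X$ compatibly with its action on the simple roots. It also commutes with $\vee$. By (i), $V_X=\bigoplus_pV_p$, where $p$ runs over the connected components of $\mB_X$. Choose highest weight vectors $w_p\in V_p$, of weights $\lambda_p$. Extend the pinned action of $\Fr$ on $\ch G$ to $V_X$ by $\Fr(w_p)=w_{\Fr p}$.

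By the uniqueness of global crystal bases \cite{Kas}, this action permutes the basis normalized by the $w_p$. It does so in the same way as $\Fr$ permutes $\mB_X$, because both permutations intertwine the Kashiwara operators and agree on highest elements. So the span $V_X^+$ of the basis vectors indexed by $\mB_X^+$ is the permutation representation of ${}^LT$ on $\mB_X^+$.

Next we construct the form. Let $\dot w_0$ be the Tits lift of the longest element of $W$. It is fixed by $\Fr$, and its square acts on $V_p$ by $\epsilon_p=(-1)^{\br{2\rho,\lambda_p}}$. A $\ch G$-invariant form that pairs each $V_p$ with $V_{p^\vee}$ is determined by the numbers $c_p=(w_p,\dot w_0w_{p^\vee})$. It is alternating and $\Fr$-invariant precisely when
\[c_{p^\vee}=-\epsilon_pc_p,\qquad c_{\Fr p}=c_p .\]
These equations have a solution with all $c_p\ne0$, provided that $\epsilon_p=-1$ whenever $p^\vee$ lies in the Frobenius orbit of $p$.

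Such a component is contained in neither half of $\mB_X$, so it contains some $\msf b_D$. The character $\mf h$ of $G$ is fixed by $\Fr$, and its value on the weights changes sign under $\vee$. Hence $\br{\mf h,\nu_D}=0$. As $\br{\mf h+2\rho,\nu_D}=1$ \cite[Remark 5.4.4]{SW}, we get $\epsilon_p=-1$.

Finally, apply the Tate twist $(\frac12)$ to $S_X$, the twist $(\frac12\br{\mf h+2\rho,\theta})$ to $V^\theta$, and the twist $(1-\frac12\br{\mf h+2\rho,\theta})$ to $(V^\theta)^*$. The form now takes values in $\ol{\mathbb Q}_\ell(1)$. The two halves $V_X^\pm$ are isotropic because $\mf c_X$ is strictly convex. The ${}^LT$-module $V_X^+$ is exactly the one in \cite[Theorems 1.1.2 and 1.1.4]{SW}, and those theorems give the formula for $\pi_!\Phi_0$. \qed

\end{document}
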